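\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}

\begin{document}
\title[Deterministic Kakeya-Type Sets]{Deterministic Kakeya-Type Sets in $\mathbb R^2$ and an asymptotic formula for the Favard length of the four-corner Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Favard length of the $n$th generation of the four-corner Cantor set is asymptotic to $c\log n/n$, where $c=4.90\ldots$ is explicit. We do so by finding the asymptotic measure of a self-similar Kakeya-type set with directions in the middle-half Cantor set. Both estimates in the probabilistic construction of Bateman and Katz hold, with exact order, for this deterministic set.
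\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the measure of the Kakeya-type sets used to show that directional maximal operators are unbounded. Bateman and Katz \cite{KB} built such sets for Cantor directions by letting a sticky map assign slopes to the tubes leaving a segment. Bateman \cite{Ba} applied the construction to general sets of directions. Hagelstein, Radillo-Murguia and Stokolos \cite{HRS} found a gap in his argument and completed it for separated sets of directions, and Kroc, Lee and Pramanik \cite{KLP} have since treated the general case. The constructions in \cite{KB,HRS} rest on two estimates for a set with $n$ generations of tubes. Near the initial segment its measure is $\gtrsim\log n/n$ for every sticky map. Away from the segment its expected measure is $\lesssim1/n$ for a random sticky map. The second estimate comes from percolation and says nothing about any given map.

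The simplest given map is the self-similar one with slopes in the middle-half Cantor set. It produces, in essence, the Besicovitch set of Kahane \cite{Kah}, whose vertical sections are the projections of the four-corner Cantor set. Measuring it is therefore Buffon's needle problem, posed by Peres and Solomyak \cite{PS}: how fast does the average length $\Fav(E_n)$ of the projections of the $n$th generation $E_n$ decay? Mattila \cite{Mat} proved the lower bound $c/n$. Bateman and Volberg \cite{BV} raised it to $c\log n/n$ using the first estimate above. Nazarov, Peres and Volberg \cite{NPV} proved the upper bound $C_\varepsilon n^{-1/6+\varepsilon}$, and Marshall \cite{Mar} replaced $1/6$ by $1/5$. Exact orders are known for random models \cite{PS,CSS}. The recent preprint \cite{Pre} is also devoted to this problem. I have not had access to its full text, so I make no comparison with it, and nothing from it is used here.

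Our main result is an asymptotic formula for $\Fav(E_n)$. It shows that the Bateman--Volberg bound has the correct order, and that the whole main term comes from small neighborhoods of one geometric sequence of slopes and its symmetric images.

The proof compares a projection with a critical branching process whose variance $\kappa$ depends on the direction. For most directions we obtain the length $2/(n\kappa)$ suggested by Kolmogorov's survival estimate. The main difficulty lies in integrating this, since $\kappa$ degenerates at the directions in which the limit set has a projection of positive length, and there are infinitely many of these (see Kenyon \cite{Ken}). The stacking of squares in Lemma \ref{l3} and the use of Salem's positivity trick in Lemma \ref{l4} follow \cite{NPV}. The gain from convolving self-similar measures in Lemma \ref{l1} is in the spirit of \cite{Sh}. Lemma \ref{l7} combines C\'ordoba's $L^4$ orthogonality with a two-point inequality of the kind used in \cite{KT}.

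In Section 2 we fix terminology, state the theorems and deduce them from five lemmas. The first three are proved in Section 3. Section 4 treats the small values of $\kappa$, and Section 5 gives the survival estimate. Section 6 contains remarks and open questions.

\section{Terminology and Statement of Main Theorems}

Let $\cC_0=[0,1]$, $\cC_{n+1}=\frac14\cC_n\cup(\frac34+\frac14\cC_n)$ and $\cC=\bigcap\cC_n$. Put $E_n=\cC_n\times\cC_n$ and $E=\cC\times\cC$. Define
$$\Fav(E_n)=\frac1\pi\int_0^\pi|\operatorname{proj}_\theta E_n|\,d\theta .$$

\begin{thm}\label{t1}
We have
$$\lim_{n\to\infty}\frac{n}{\log n}\Fav(E_n)=\frac{18}{\pi}\sum_{j=0}^\infty\frac{8^{-j}}{(1+4^{-2j-1})^{3/2}}=4.90\ldots$$
\end{thm}

We regard $z=(v,b)$ as the line of slope $v$ and intercept $b$, and write $\pi_xz=b+xv$. Let $K_n$ be the union of the lines in $E_n$. Its section above $x$ has length
$$a_n(x)=|\pi_xE_n|.$$
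The $4^n$ tubes of $K_n$ tile the segment $\{\frac12\}\times[0,\frac32]$, and their slopes are given by a sticky map on the $4$-adic tree of this segment. Put $X=[\frac12,1]$ and $X_t=[\frac12+\frac t2,\frac12+t]$.

\begin{thm}\label{t2}
For every continuous function $w\ge0$ on $X$,
$$\lim_{n\to\infty}\frac n{\log n}\int_Xa_n(x)w(x)\,dx=\frac94\,w(\tfrac12).$$
For every nondegenerate closed interval $J\subset(\frac12,1]$, the quantity $n\int_Ja_n$ has a finite positive limit.
\end{thm}

Thus the parts of $K_n$ above $[\frac12,\frac34]$ and $[\frac34,1]$ are explicit counterparts of the sets in Lemmas 1 and 2 of \cite{HRS}.

Let $\cQ_n$ be the family of $4^n$ squares forming $E_n$, and let $z_Q$ be the lower left corner of $Q$. Let $\lambda$ be the natural probability measure on $\cC$, let $\mu=\lambda\times\lambda$, and let $\nu=\nu_x$ be the image of $\mu$ under $\pi_x$. The measure $\nu_{1/2}$ has density $\frac23\chi_{[0,3/2]}$. For $x=\frac12+t\in X$, the projections of the two middle squares of $\cQ_1$ overlap in an interval of length $t$. Each outer projection is separated from the others by a gap of length $t/2$.

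Write $\psi^\eta(y)=\eta\psi(\eta y)$ and $\psi_m=\psi^{4^m}$. Let $\rho$ be the triangular probability density on $[-3,3]$, and put
$$\phi=\rho_0*\rho_1*\rho_2*\cdots,\qquad\Phi=\phi*\phi.$$
Then $\phi$ is smooth, even, and positive exactly on $(-4,4)$, and $\phi_m=\rho_m*\phi_{m+1}$. Suppressing $x$, define
$$F_m=\phi_m*\nu,\qquad G_m=\|F_m\|_2^2,\qquad\kappa_m=G_m-G_{m-1}.$$
Note that $F_m\gtrsim1$ on $\pi_xE_m$, and that $G_m\gtrsim1$. The part of $F_m$ coming from $Q\in\cQ_l$ is $F_m^Q(y)=F_{m-l}(4^l(y-\pi_xz_Q))$. Hence, for $l\le m$,
\begin{equation}\label{pair}
G_m-G_{m-l}=\sum_{Q\ne Q'\in\cQ_l}\int_Q\int_{Q'}\Phi_m(\pi_x(z-z'))\,d\mu\,d\mu .
\end{equation}
Since $0\le\hat\phi_m\le\hat\phi_n$ for $m\le n$, we also have
\begin{equation}\label{orth}
\|F_n-F_m\|_2^2\le G_n-G_m .
\end{equation}
Finally, put $c_n(Q,Q')=\langle F_n^Q,F_n^{Q'}\rangle-\langle F_{n-1}^Q,F_{n-1}^{Q'}\rangle$.

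\begin{lem}\label{l1}
There are $\theta<1$ and $p>1$ such that, for $n>m\ge1$,
$$\sum_{Q\neq Q'\in\cQ_m}\int_X|c_n(Q,Q')|\,dx\lesssim m\,\theta^{n-m},\qquad\|\kappa_n-\kappa_{n-1}\|_{L^p(X)}\lesssim\theta^n.$$
\end{lem}

In particular $\kappa=\lim\kappa_m$ exists almost everywhere and in $L^p(X)$. Define
$$R=\frac1\kappa\Big(G_0+\sum_{m\ge1}|\kappa_m-\kappa|\Big)\in(0,\infty],$$
so that $1/\kappa\lesssim R$ and $G_m/\kappa\le m+R$.

For large $N$ we always write $k=\lceil C_0\log N\rceil$. We call $x\in X$ \emph{$N$-regular} if
\begin{equation}\label{reg}
\sum_{m\ge k}|\kappa_m-\kappa|+\sum_{m\le3N}\ \sum_{n\ge m+k}\ \sum_{Q\ne Q'\in\cQ_m}|c_n(Q,Q')|\le N^{-10}.
\end{equation}
By Lemma \ref{l1} we may fix $C_0$ so that the other $x$ form a set of measure at most $N^{-10}$, and so that $4^{-k}\le N^{-10}$.

\begin{lem}\label{l2}
Let $x=\frac12+t$.

\textup{(a)} If $\psi$ is a Schwartz function, $\eta\ge2$ and $t\in\mathbb R$, then
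$$\|\psi^\eta*(\nu_x-\nu_{1/2})\|_1\lesssim_\psi|t|\log\eta.$$

\textup{(b)} Fix $A$. As $t\downarrow0$, we have $G_m\lesssim_A1$ and $\kappa_m=(\frac89+o(1))t$, uniformly for $m$ with $4^{-m}\le t^2$ and $m\le A\log(1/t)$.
\end{lem}

\begin{lem}\label{l3}
If $x$ is $N$-regular and $1\le n\le N$, then $a_n(x)\lesssim G_k/(n\kappa)$.
\end{lem}

\begin{lem}\label{l4}
There are $c,C>0$ such that, for large $N$,
$$|\{x\in[\tfrac12+\tfrac CN,1]:R(x)\ge N\}|\lesssim N^{-1-c}.$$
\end{lem}

\begin{lem}\label{l5}
For $0<\gamma<1$ there is $c_\gamma>0$ with the following property. If $N^{\gamma-1}\le t\le\frac12$, then $a_N=(2+o(1))/(N\kappa)$ on $X_t$, outside a set of measure at most $N^{-c_\gamma}t$. Here $o(1)\to0$ as $N\to\infty$, uniformly in $t$ and $x$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t2}]
Suppose $Y\subset X_t$ and $|Y|\le\varepsilon t$, with $\varepsilon$ small. Splitting $R$ at the height $\varepsilon^{-1/2}/t$ and using Lemma \ref{l4} gives
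\begin{equation}\label{ui}
\int_YR\lesssim\varepsilon^{1/2}+\varepsilon^{c/2}.
\end{equation}
Apply Lemma \ref{l2}(b) and \eqref{reg} with $N\approx1/t$, and apply \eqref{ui} to the irregular points. We find that $\int_{X_t}1/\kappa\to\frac98\log2$ as $t\to0$.

Now fix $\gamma$ and let $N\to\infty$. Points that are not $N$-regular are negligible, and at the others $Na_N\lesssim\min(N,k+R)$ by Lemma \ref{l3}. Lemma \ref{l4} gives $|\{R>T\}|\lesssim1/T$, so
$$N\int_{1/2}^{1/2+N^{\gamma-1}}a_N\lesssim1+\gamma\log N.$$
For dyadic $t\in[N^{\gamma-1},\frac12]$ we use Lemma \ref{l5}. By \eqref{ui}, its exceptional sets contribute $o(1)$ in total to both $N\int a_N$ and $\int1/\kappa$. Therefore
\begin{align*}
N\sum_t\int_{X_t}a_Nw&=(2+o(1))\sum_t\int_{X_t}\frac w\kappa+o(1)\\
&=\Big(\frac94(1-\gamma)w(\tfrac12)+o(1)\Big)\log N.
\end{align*}
Letting $\gamma\to0$ proves the first statement. The same argument gives $N\int_Ja_N\to2\int_J1/\kappa$, which is finite by Lemma \ref{l4}.
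\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By symmetry,
$$\Fav(E_n)=\frac4\pi\int_0^1a_n(x)(1+x^2)^{-3/2}\,dx.$$
For $x\in X$, the set $\cC_n+\frac1{4x}\cC_n$ consists of two nonoverlapping translates of $\frac1{4x}(\cC_n+x\cC_{n-1})$. For $x\in[\frac14,1]$, the set $\cC_n+4^{-j}x\cC_n$ consists of $2^j$ disjoint translates of $4^{-j}(\cC_{n-j}+x\cC_n)$. In these respective ranges,
$$a_n(x)\le2x\,a_n(\tfrac1{4x})\le a_{n-1}(x),\qquad a_n(x)\le2^ja_n(4^{-j}x)\le a_{n-j}(x).$$
By Theorem \ref{t2}, the integral over $[4^{-j-1},4^{-j}]$ is thus asymptotic to
$$\tfrac92\,8^{-j}(1+4^{-2j-1})^{-3/2}\log n/n.$$
It is also $O(8^{-j}\log n/n)$ uniformly for $j\le n/2$, and the remaining $x$ contribute $O(2^{-n})$. Summing in $j$ completes the proof.
\end{proof}

\section{Proofs of Lemmas \ref{l1}, \ref{l2} and \ref{l3}}

\begin{proof}[Proof of Lemma \ref{l1}]
Let $g(\eta)=|\hat\lambda(\eta)|^2=\prod_{i\ge1}\cos^2(\frac324^{-i}\eta)$. This is the Fourier transform of the law of $3\sum\epsilon_i4^{-i}$, where the $\epsilon_i$ are independent and equal $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. The squares of the masses that this law gives to the $4$-adic intervals of length $4^{-i}$ have sum $O((3/8)^i)$. Since $g'$ is the transform of a measure dominated by the same law, Plancherel's theorem gives
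\begin{equation}\label{g}
\int_{|\eta|\le4^i}(g^2+g'^2)\lesssim(3/2)^i\qquad(i\ge0).
\end{equation}
Let $A_j(x,\cdot)$ have Fourier transform $(\hat\Phi_j-\hat\Phi_{j-1})(\eta)g(\eta)g(x\eta)$. It is supported in a fixed interval. We have $\kappa_j=A_j(x,0)$ and
$$c_{m+j}(Q,Q')=4^{-m}A_j\big(x,4^m\pi_x(z_Q-z_{Q'})\big)\qquad(Q,Q'\in\cQ_m).$$
The multiplier $\hat\Phi_j-\hat\Phi_{j-1}$ vanishes to second order at $0$ and decays rapidly beyond $4^j$. Using \eqref{g} first in $x$ and then in $\eta$, we obtain
$$\int_X\int\big(|A_j|^2+16^{-j}|\partial_xA_j|^2\big)\,du\,dx\lesssim(9/16)^j.$$
Partition $X$ into intervals $J$ of length $4^{-j}$ and put $B_J(u)=\sup_{x\in J}|A_j(x,u)|$. By Sobolev's inequality, $\sum_J|J|\,\|B_J\|_2^2\lesssim(9/16)^j$.

If $z,z'$ lie in different squares of $\cQ_1$ and $|\pi_x(z-z')|<\frac14$, then $|v-v'|\ge\frac12$. Hence \eqref{pair} gives $\int_X\kappa_j\lesssim1$. Also $\kappa_j\lesssim(3/2)^j$ on $X$, by \eqref{g} and Cauchy--Schwarz. Thus $\int_X\kappa_j^2\lesssim(3/2)^j$.

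Let $\Sigma$ be the part of the sum in the lemma in which $Q,Q'$ lie in different squares of $\cQ_1$. Suppose first that $n$ is large and $m\ge2n/3$, and put $j=n-m$. If $c_n(Q,Q')$ does not vanish on $J$, then the change of variable $u=4^m\pi_x(z_Q-z_{Q'})$ gives
$$\int_J|c_n(Q,Q')|\,dx\lesssim16^{-m}\|B_J\|_2.$$
For such a pair, $|\pi_x(z-z')|\le2\cdot4^{-j}$ throughout $J\times Q\times Q'$. By \eqref{pair}, the number of these pairs is $\lesssim16^m\int_J\kappa_j$. Consequently
$$\Sigma\lesssim\sum_J\|B_J\|_2\int_J\kappa_j\lesssim\Big(\frac9{16}\cdot\frac32\Big)^{j/2}=\Big(\frac{27}{32}\Big)^{j/2}.$$
Subdividing the squares can only increase $\Sigma$, so $\Sigma\lesssim\theta^{n-m}$ for all $m<n$. Grouping pairs by their smallest common square and rescaling gives the first assertion. The case $m=1$ is the second assertion with $p=1$. Interpolation with the bound $(3/2)^n$ gives it for some $p>1$, with a larger $\theta<1$.
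\end{proof}

\begin{proof}[Proof of Lemma \ref{l2}]
(a) Let $T_x$ send a measure to the average of its images under the four maps $y\mapsto\pi_xz_Q+y/4$, $Q\in\cQ_1$. This operator fixes $\nu_x$ and does not increase total variation. Since $\|T_x\nu_{1/2}-\nu_{1/2}\|\lesssim|t|$, we get $\|T_x^n\nu_{1/2}-\nu_{1/2}\|\lesssim n|t|$. Moreover $T_x^n\nu_{1/2}$ and $\nu_x$ are images of $\mu$ under maps that differ by at most $4^{-n}|t|$. Choose $4^n\approx\eta$.

(b) Choose $l$ with $t\le4^{-l}<4t$. For $i\le l$ and $Q\in\cQ_i$, the points $\pi_xz_Q$ lie within $4^{-i}$ of distinct multiples of $\frac324^{-i}$. Hence $\|F_m\|_\infty\le C\|F_{m-i}\|_\infty$ for $m\ge i$. Iteration gives $G_m\le\|F_m\|_\infty\lesssim_A1$.

By \eqref{pair}, $\kappa_m=2\langle F_m^Q,F_m^{Q'}\rangle$, where $Q,Q'$ are the middle squares of $\cQ_1$. The convex hulls of the two supports overlap in an interval of length $t+o(t)$. On this interval each function comes only from the extreme descendant of its square in $\cQ_l$, so it is a rescaled copy of $F_{m-l}$. By (a), $F_{m-l}\to\frac23\chi_{[0,3/2]}$ in $L^1$, and these functions are uniformly bounded. Thus $\kappa_m=2\cdot\frac49t+o(t)$.
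\end{proof}

\begin{proof}[Proof of Lemma \ref{l3}]
We may assume $\kappa\ge1/N$. Given $H\ge1$, call $Q\in\cQ_m$ \emph{heavy} if $|\pi_x(z_Q-z_{Q'})|\le4^{-m}$ for more than $H$ squares $Q'\in\cQ_m$. By the weak type maximal inequality for $\nu$, the projections of all heavy squares cover a set of measure $O(1/H)$.

Let $\mathcal A_m\subset\cQ_m$ consist of the squares contained in no heavy square. Put
$$p_m=4^{-m}\#\mathcal A_m,\qquad S_m=\Big\|\sum_{Q\in\mathcal A_m}F^Q_{m+k}\Big\|_2^2.$$
For $Q\in\cQ_m$, the product $\langle F^Q_{m+k},F^{Q'}_{m+k}\rangle$ is nonzero for only $O(H)$ children $Q'$ of squares in $\mathcal A_{m-1}$, and it is at most $4^{-m}G_k$. The same holds with $m+k-1$ in place of $m+k$. Hence $S_m\lesssim HG_k$ and
$$S_m\ge S_{m-1}-CHG_k(p_{m-1}-p_m)+\sum_{Q,Q'\in\mathcal A_m}c_{m+k}(Q,Q').$$
The diagonal terms of the last sum add up to $p_m\kappa_k$. Summing in $m$ and using \eqref{reg} gives $np_n\kappa\lesssim HG_k$.

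Take $H=cn\kappa/G_k$ with $c$ so small that $p_n\le\frac14$. By self-similarity,
$$a_{2n}\le\frac{CG_k}{n\kappa}+\frac14a_n.$$
This inequality is trivial if $H<1$. Induction over powers of two, and the monotonicity of $a_n$, finish the proof.
\end{proof}

\section{Proof of Lemma \ref{l4}}

Let $Z$ be the set of $N$-regular $x$ with $R(x)\ge N$, and write $G=G_k$. For $x\in Z$ we have $N\kappa\le G+k\kappa+N^{-10}$, so
\begin{equation}\label{small}
\kappa_m\lesssim G/N\qquad(m\ge k).
\end{equation}
We first show that $\nu$ is then very close to $G$ times Lebesgue measure near most of its points. We then show that a small change of $x$ destroys this property.

\subsection*{Flatness}
Fix $x\in Z$. We claim that
\begin{equation}\label{bool}
\int F_n|F_n-G|\lesssim kG/N\qquad(k\le n\le20k).
\end{equation}
Put $l=n+k$, $F=F_{l+k}$ and $\chi=\rho_n*\cdots*\rho_{l+k-1}$, so that $\chi*F=F_n$. The functions $\chi*F^2-F_n^2$ and $F^2-\sum_{Q\in\cQ_l}(F^Q)^2$ are nonnegative. Their integrals are $G_{l+k}-G_n$ and $G_{l+k}-G_k$, both $O(kG/N)$ by \eqref{small}. Next, $(F^Q)^2-GF^Q$ has integral zero, $L^1$ norm at most $2G4^{-l}$, and support of diameter $O(4^{-l})$. Since $\|\chi'\|_1\lesssim4^n$, its convolution with $\chi$ has norm $O(4^{-k}G4^{-l})$. These three facts give \eqref{bool}.

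Let $Q(z)$ be the square of $\cQ_{4k}$ containing $z\in E$, and define
\begin{align*}
e(z)=\frac1N&+\frac1G\int_{E\setminus Q(z)}\phi_{6k}(\pi_x(z'-z))\,d\mu(z')\\
&+\sum_{m=2k}^{6k}4^m\int_{|y-\pi_xz|\le10\cdot4^{-m}}\Big|\frac{F_{20k}(y)}G-1\Big|\,dy.
\end{align*}
Then
\begin{equation}\label{e}
\int e\,d\mu\lesssim k^2/N.
\end{equation}
Indeed, the second term is controlled by \eqref{pair} and \eqref{small}, since $\phi\lesssim\Phi$. The $m$th summand has integral $\lesssim G^{-1}\int F_{m-1}|F_{20k}-G|$. This is $O(k/N)$ by \eqref{bool}, \eqref{orth} and the inequality
$$a|b-G|\le2b|b-G|+a|a-G|+2(a-b)^2\qquad(a,b\ge0),$$
which is checked separately for $b\ge a/2$ and $b<a/2$.

Let $\Psi$ be supported in $[-9,9]$, with $|\Psi|\lesssim1$ and Lipschitz constant at most $4^k$. Replacing $\nu$ by $F_{20k}\,dy$, we see that for $2k\le m\le6k$,
\begin{equation}\label{flat}
\int\Psi_m(\pi_x(z'-z))\,d\mu(z')=G\int\Psi+O(Ge(z)).
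\end{equation}

\subsection*{Instability}
Put $s=4^{-3k}$. For $z,z'\in E$, let $d(z,z')$ be the length of the smallest construction interval of $\cC$ containing both slopes, with $d=0$ if the slopes agree. Then $d$ satisfies the ultrametric inequality, and $d/2\le|v-v'|\le d$. Let
$$S_r(x)=\{z\in E:\ |\pi_x(z-z')|\le8s\text{ and }d(z,z')\ge4^rs\text{ for some }z'\in E\},$$
and put $\beta_r=\mu(S_r)$. Then $1=\beta_0\ge\beta_1\ge\dots\ge\beta_{3k+1}=0$.

\begin{lem}\label{l6}
Let $0\le r\le3k$, let $M,\sigma>0$, and let $I$ be an interval of length $4^{-r}$. The set
$$Y=\{x\in Z\cap I:M\le G<2M,\ \sigma\le\beta_r<2\sigma\}$$
satisfies $|Y|\lesssim k^{11}M(N\sigma)^{-1}|I|$.
\end{lem}

\begin{proof}
Put $\tau=k^5M/(N\sigma)$. We may assume that $M\gtrsim1$ and $\tau\le1/k$. Let $\delta$ be a small absolute power of $\frac14$, to be chosen in Step 3.

For $\ell\ge4^rs$, call a pair $z,z'\in E$ a \emph{junction of size $\ell$ at $x$} if:
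\begin{itemize}
\item $|\pi_x(z-z')|\le\delta s$ and $d(z,z')=\ell$;
\item $d(z,z'')\le\ell$ for every $z''\in E$ with $|\pi_x(z''-z)|\le10s$;
\item $M|J|/2\le\nu(J)\le4M|J|$ for every interval $J$ of length at least $\delta s$ lying within $10s$ of $\pi_xz$.
\end{itemize}

\emph{Step 1: there are many junctions.} Let $x\in Y$. By \eqref{e}, the points $z_0\in S_r$ with $e(z_0)\le k^{-2}$ have measure at least $\sigma/2$. For such a point apply \eqref{flat} with $4^{-m}\approx100ks$. It shows that $M|J|/2\le\nu(J)\le4M|J|$ for all intervals $J$ of length at least $\delta s/2$ within $100ks$ of $\pi_xz_0$. So any two points of $E$ projecting into this window are joined by a chain in $E$ whose projections are monotone, with steps at most $\delta s$.

Since $z_0\in S_r$ and $d$ is an ultrametric, some such step $(z,z')$ within $8s$ of $\pi_xz_0$ has $d(z,z')\ge4^rs$. If it is not a junction, the same reasoning gives a step with larger $d$ within $10s$ of it. The value of $d$ can increase at most $3k$ times, so there is a junction within $40ks$ of $\pi_xz_0$.

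Each window has mass $O(Mks)$. We can therefore choose $\gtrsim\sigma/(kMs)$ points $z_0$ with $100ks$-separated projections. It follows that, for some $\ell=\ell(x)$, there are $\gtrsim\sigma/(k^2Ms)$ junctions of size $\ell$ with $10s$-separated projections.

There are $O(k)$ values of $\ell$. Fix one, and fix a subinterval $I'\subset I$ of length $\delta s/\ell$. It suffices to show that $Y'=\{x\in Y\cap I':\ell(x)=\ell\}$ satisfies $|Y'|\lesssim k^5\tau|I'|$.

\emph{Step 2: representatives independent of $x$.} Fix $x_0\in Y'$. If $d(z,z'')\le\ell$, then $\pi_x(z-z'')$ varies by at most $\delta s$ on $I'$. Partition $E$ into cells: two points are in the same cell if $d<\ell$ and their images under $\pi_{x_0}$ lie in the same interval $[i\delta s,(i+1)\delta s)$. For each cell fix a construction square of side $\delta s$ that meets it, and call it the representative. A point of the cell and a point of $E$ in its representative satisfy $d<\ell$, and their projections differ by at most $4\delta s$ for all $x\in I'$.

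Let $U$ be the union of the representatives of those cells that contain a member of a junction of size $\ell$ at some $x\in Y'$. For such a junction $(z,z')$, the points $z''$ with $|\pi_x(z''-z)|\le s$ have mass at least $Ms$. They satisfy $\max(d(z'',z),d(z'',z'))=\ell$, and under $\pi_{x_0}$ they project within $2s$ of both $z$ and $z'$. So they belong to $S_r(x_0)$. A given $z''$ arises in this way from only $O_\delta(1)$ cells. Hence there are $O_\delta(\sigma/(Ms))$ such cells, and
$$\mu(U)\lesssim_\delta\sigma/M.$$

\emph{Step 3: a large first moment.} Define
$$w_m(x,z)=\int\phi_m(\pi_x(z''-z))(v''-v)\,d\mu(z'').$$
Let $x\in Y'$, and let $z_1,z_2\in E$ lie in the two representatives attached to a junction of size $\ell$ at $x$. Then $|\pi_x(z_1-z_2)|\le9\delta s$ and $|v_1-v_2|\ge\ell/2$. The definition of a junction gives $F_{3k}(\pi_xz_1)\gtrsim M$ and
$$w_{3k}(x,z_1)-w_{3k}(x,z_2)=(v_2-v_1)F_{3k}(\pi_xz_1)+O(\delta M\ell),$$
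with absolute constants. Fix $\delta$ so that the first term dominates. Then $|w_{3k}|\gtrsim M\ell$ at all points of $E$ in one of the two representatives.

By \eqref{e}, $\mu\{e>\tau\}\lesssim\sigma/(k^3M)$. Thus Step 1 provides a set $U_x\subset U$ with $\mu(U_x)\gtrsim\sigma/(k^2M)$ whose points $z$ satisfy $e(z)\le\tau$, $|w_{3k}(x,z)|\gtrsim M\ell$, and
\begin{equation}\label{range}
d(z,z'')\le\ell\quad\text{whenever }z''\in E\text{ and }|\pi_x(z''-z)|\le9s.
\end{equation}
For these $z$, split the integral defining $w_{6k}$ over $Q(z)$ and its complement. This gives $|w_{6k}|\lesssim4^{-4k}M+\tau M\ell=o(M\ell)$. So for some $m$ with $3k\le m<6k$,
\begin{equation}\label{jump}
|w_{m+1}(x,z)-w_m(x,z)|\gtrsim M\ell/k.
\end{equation}

\emph{Step 4: transversality.} Fix $z$ and $m$. Let $Y_{z,m}$ be the set of $x\in Y'$ for which $e(z)\le\tau$, \eqref{range} and \eqref{jump} hold. Let $\Psi$ be the compactly supported primitive of $\phi_1-\phi_0$; it is odd. Put $\Lambda=4^m\ell$ and
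$$f(x)=\int_{d(z,z'')\le\ell}\Psi_m(\pi_x(z''-z))\,d\mu(z'').$$
At $x\in Y_{z,m}$ the restriction on $z''$ is vacuous, by \eqref{range}. Hence $|f(x)|\lesssim M\tau$ by \eqref{flat}, and
$$|f'(x)|=4^m|w_{m+1}-w_m|\gtrsim M\Lambda/k.$$
At points within $1/\Lambda$ of $x$, only those $z''$ with $|\pi_x(z''-z)|\le5\cdot4^{-m}$ contribute to $f$. They have mass $O(M4^{-m})$ by \eqref{flat}, so $|f''|\lesssim M\Lambda^2$ there.

Consequently two points of $Y_{z,m}$ within $c/(k\Lambda)$ of each other are in fact within $Ck\tau/\Lambda$. Since $|I'|\gtrsim1/\Lambda$, we get $|Y_{z,m}|\lesssim k^2\tau|I'|$. Summing in $m$ and integrating over $z\in U$ yields
$$\frac{\sigma}{k^2M}|Y'|\lesssim k^3\tau|I'|\,\frac\sigma M,$$
as required.
\end{proof}

\subsection*{Completion of the proof}
Suppose $r+2<3k$, $z\notin S_{r+1}$ and $|\pi_x(z-z')|\le8s$. Then both coordinates of $z-z'$ are at most $9\cdot4^rs$ in modulus, so $z,z'$ lie in the same square of $\cQ_{3k-r-2}$. Hence \eqref{pair}, \eqref{flat} and \eqref{e} give
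\begin{equation}\label{beta}
G_{3k}-G_{r+2}\le CG(\beta_{r+1}+k^2/N)\qquad(x\in Z).
\end{equation}
This is trivially true for larger $r$. Put $\alpha=1/1000$ and $t=x-\frac12$. We divide $Z$ into three parts.

\emph{Case 1: $C/N\le t\le N^{-\alpha}$.} By Lemma \ref{l2}(b), $G\lesssim1$ and $\kappa_k\ge t/2$. If $C$ is large this contradicts \eqref{small}, so this part is empty.

\emph{Case 2: $G\ge N^\alpha$.} Let $r$ be the largest integer with $\beta_r\ge c_0$, where $c_0$ is a small constant. Then $G_{r+2}\ge G/2$ by \eqref{beta}, and in particular $r\ge1$. Fix $r$ and the dyadic size $M$ of $G$; there are $O(k^2)$ choices.

If $|x'-x|\le4^{-r}$, then $\Phi_{r+2}(\pi_x(z-z'))\lesssim\Phi_r(\pi_{x'}(z-z'))$, and so $G_r(x')\gtrsim M$. Lemma \ref{l1} gives $\|G_r\|_{L^p(X)}\lesssim k$. The $4$-adic intervals of length $4^{-r}$ containing such points $x$ therefore have total length $O((k/M)^p)$. Applying Lemma \ref{l6} in each, we see that this part has measure $\lesssim k^CN^{-1-\alpha(p-1)}$.

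\emph{Case 3: $G\le N^\alpha$ and $t\ge N^{-\alpha}$.} Choose $r$ with $4^r\approx N^{1/10}$. The $2^{r+2}$ squares of $\cQ_{r+2}$ on the diagonal $v=b$ have projections disjoint from those of all other squares of that generation. Each of these projections contains a gap of $\pi_xE$ of length $\approx t4^{-r}$. On the middle half of the gap, $F_{r+2}\gtrsim1$ and $F_{3k}=0$. By \eqref{orth} and \eqref{beta},
\begin{equation}\label{bl}
\beta_r\gtrsim N^{-2\alpha}2^{-r}.
\end{equation}

It remains to show that few intervals of length $4^{-r}$ contain such $x$. Let
$$\Pi_m(\eta)=\prod_{i=0}^{m-1}\cos^2(\tfrac324^i\eta)\cos^2(\tfrac324^ix\eta),\qquad d\omega_m=4^m\Pi_m\,d\eta.$$
By Plancherel's theorem,
$$2\pi G_{m+j}=\int\hat\phi(4^{-j}\eta)^2g(\eta)g(x\eta)\,d\omega_m.$$
The exponential sum $4^m\Pi_m$ has nonnegative coefficients and constant term at least $1$. Testing it against triangle functions and their translates gives $\omega_m([-T,T])\ge T$, and $\omega_m(J)\lesssim G_m$ for every unit interval $J$. Hence $\omega_k([1,T])\ge1$ for $T=CN^\alpha$. On the other hand,
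$$\int_1^Tg(\eta)g(x\eta)\,d\omega_k\lesssim G_{2k}-G_k\lesssim kN^{\alpha-1},$$
and $g(\eta)\ge g(\eta)g(2\eta)=\sin^2(\frac32\eta)/(\frac32\eta)^2$. So $\min(|\sin\frac32\eta|,|\sin\frac32x\eta|)\le N^{-1/5}$ on a subset of $[1,T]$ of $\omega_k$-measure at least $\frac12$.

We obtain an interval $J$ of length $O(N^{-1/5})$, centered at a zero $\eta_0$ of one of these sines, for which
$$N^{-\alpha}\lesssim\omega_k(J)\le\omega_{k-r}(\{4^r\eta:\eta\in J\})\,\sup_J\Pi_r\lesssim N^\alpha\sup_J\Pi_r.$$
Since $|\Pi_r'|\lesssim4^r$, it follows that $\Pi_r(\eta_0)\gtrsim N^{-2\alpha}$. Write $W(\xi)=\prod_{i=0}^{r-1}\cos^2(\pi4^i\xi)$. We have shown that $W(qx)$ or $W(q/x)$ is $\gtrsim N^{-2\alpha}$ for some integer $1\le q\lesssim N^\alpha$. This persists when $x$ moves by $cN^{-3\alpha}4^{-r}$.

Now $\int_0^1W^2=(3/8)^r$. By Chebyshev's inequality, the $4$-adic intervals of length $4^{-r}$ containing such $x$ have total length $O(N^{8\alpha}(3/8)^r)$. By Lemma \ref{l6} and \eqref{bl}, this part of $Z$ has measure
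$$\lesssim k^CN^{11\alpha-1}(3/4)^r\lesssim k^CN^{-1+0.011-0.02}.$$
The irregular points have measure at most $N^{-10}$, so Lemma \ref{l4} follows. \qed

\section{Proof of Lemma \ref{l5}}

We first show that the increments of $F_m$ are usually small compared with $F_m$ where the latter is large. Define
$$\cM_m(y)=\sup_{r\ge4^{-m}}r^{-1}\nu([y-r,y+r]).$$
Then $F_m\lesssim\cM_m$ and $\cM_{m+1}\le4\cM_m$. The function $\cM_m$ changes by a bounded factor over distances $O(4^{-m})$, and $\|\cM_m\|_2^2\lesssim G_m$ by the maximal theorem.

\begin{lem}\label{l7}
Let $0<\delta<1$, $1/N\le t\le\frac12$ and $k\le m\le3N$. Then
$$\int_{X_t}\int|4^{-m}F_m'|^4\cM_m^{-7/4}\,dy\,dx\lesssim_\delta N^{4\delta}t^2.$$
\end{lem}

\begin{proof}
Put $L=N^\delta$, $\omega(y)=(1+y^2)^{-1}$ and $\zeta(x)=\omega((x-\frac12)/t)^5$. Let $\psi$ range over a bounded set of Schwartz functions with Fourier support in $[1,1.1]$. For $\eta>0$ and a construction interval $u$ of $\cC$, define
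\begin{gather*}
\Gamma_u(x,y)=\int_{v\in u}\psi^\eta(y-\pi_xz)\,d\mu,\qquad D_u(x,y)=\int_{v\in u}\omega^{\eta/L}(y-\pi_xz)\,d\mu,\\
\mathcal J_u=\iint_{\mathbb R^2}\zeta\,|\Gamma_u|^4D_u^{-7/4}\,dy\,dx.
\end{gather*}
Note that $|\Gamma_u|\lesssim LD_u$. We claim that if $u$ has children $u_0,u_1$ and $\eta|u|\ge L/t$, then for large $N$
\begin{equation}\label{step}
\mathcal J_u\le(1+1/N)(\mathcal J_{u_0}+\mathcal J_{u_1}).
\end{equation}

Write $\Gamma_i=\Gamma_{u_i}$. Restrict to a line whose slope is the left endpoint of $u$, parametrized by $x$. There the frequencies of $\Gamma_0$ and $\Gamma_1$ lie in $-\eta|u|[0,0.275]$ and $-\eta|u|[0.75,1.1]$. Hence
$$|\Gamma_u|^4=|\Gamma_0|^4+|\Gamma_1|^4+4|\Gamma_0\Gamma_1|^2+\Xi,$$
where all frequencies of $\Xi$ have modulus at least $\eta|u|/8$. On the same line the weight $W=\zeta D_u^{-7/4}$ satisfies $|W^{(i)}|\lesssim_i(\eta|u|/L)^iW$. Under translation by $h$ it changes by a factor at most $C(1+|h|\eta|u|/L)^C$.

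Let $\beta$ be a Schwartz kernel at scale $(\eta|u|)^{-1}$ whose transform equals $1$ near $0$ and vanishes on a neighborhood of the frequencies of $\Xi$. Then $\int\Xi W=\int\Xi(W-\beta*W)$, and Taylor's theorem gives $|W-\beta*W|\lesssim_iL^{-i}W$ for every $i$. So the contribution of $\Xi$ is at most $1/N$ times that of the other terms.

Put $p_i=D_{u_i}/D_u$ and $r=p_1/p_0$. We have $p_0^{-7/4}-1=\frac74r\int_0^1(1+\xi r)^{3/4}d\xi$, and similarly for $p_1$ with $1/r$ in place of $r$. Since $(1+\xi r)(1+\xi/r)\ge(1+\xi)^2$, Cauchy--Schwarz gives
$$(p_0^{-7/4}-1)(p_1^{-7/4}-1)\ge(2^{7/4}-1)^2>4.$$
Therefore $|\Gamma_0|^4+|\Gamma_1|^4+4|\Gamma_0\Gamma_1|^2\le\sum_ip_i^{-7/4}|\Gamma_i|^4$, which proves \eqref{step}.

Iterate \eqref{step} down to the first generation $l$ for which $\eta'=4^{-l}\eta<L/t$. This costs a factor $O((1+\eta)^{1/N})$. At that generation use
$$|\Gamma_u|^4D_u^{-7/4}\lesssim L^2|\Gamma_u|^{9/4}.$$
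Comparison with $\nu_{1/2}$ shows that $\mu\{v\in u,\ \pi_xz\in J\}\le|J|+|u||x-\frac12|$ for every interval $J$. Thus $|\Gamma_u|\lesssim L(1+|x-\frac12|/t)$. By self-similarity and Lemma \ref{l2}(a),
$$\sum_u\int|\Gamma_u|\,dy\le\|\psi^{\eta'}*\nu_x\|_1\lesssim\begin{cases}|x-\frac12|\log N+t,&\eta\ge L/t,\\1,&\eta<L/t.\end{cases}$$
Hence $\mathcal J_{[0,1]}\lesssim_\delta(1+\eta)^{1/N}L^4t^2$ in the first case, and $\mathcal J_{[0,1]}\lesssim L^4t$ in the second.

Finally, a smooth partition of unity in frequency writes $4^{-m}F_m'$ as the real part of a sum, over $i\in\mathbb Z$, of functions $\Gamma_{[0,1]}$ with $\eta=4^m(1.04)^i$. The coefficients are $O(\min(1.04^i,1.04^{-10i}))$, and for the $i$th term $D_{[0,1]}\lesssim(1+1.04^i)\cM_m$. The coefficients with $\eta<L/t$ have sum $O(N^{-8})$. Minkowski's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l5}]
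Put $P=N^{\gamma/2000}$. We consider the $N$-regular points $x\in X_t$ for which
\begin{equation}\label{good}
G_k\le P,\qquad\kappa\ge t/P,\qquad\sum_{m=k}^{3N}\int|4^{-m}F_m'|^4\cM_m^{-7/4}dy\le PNt.
\end{equation}
The other points of $X_t$ have measure $O(kP^{-1/2}t)$. For the third condition this follows from Lemma \ref{l7}. If $t\le P^{-1/2}$, the first two conditions hold by Lemma \ref{l2}(b). If $t>P^{-1/2}$, they fail on a set of measure $O(k/P)$, by $\int_XG_k\lesssim k$ and Lemma \ref{l4}.

Fix such an $x$ and put $H=N\kappa$. Then $H\ge P^{1999}$, $\kappa\lesssim P$, and $G_{3N}\lesssim H$. Let $B=\lceil P^{20}\rceil$. We study consecutive blocks $[n,n+B]\subset[B,2N]$.

\emph{Step 1: the variance in a block.} Let $\chi=\rho_n*\cdots*\rho_{n+B-1}$ and $V=\chi*F_{n+B}^2-F_n^2$. We claim that
\begin{equation}\label{var}
\|V-B\kappa F_n\|_1\lesssim k\kappa.
\end{equation}
Put $l=n+k$. The kernel $\chi$ is within $O(4^{-2k})$ of $\rho_n*\cdots*\rho_{l+k-1}$ in $L^1$. So, up to an error $O(4^{-k}H)$ in $L^1$, the function $\chi*F_{l+k}^2-F_n^2$ is nonnegative with integral $G_{l+k}-G_n\lesssim k\kappa$. The rest of $V$ is
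$$\sum_{Q,Q'\in\cQ_l}\chi*\big(F^Q_{n+B}F^{Q'}_{n+B}-F^Q_{l+k}F^{Q'}_{l+k}\big).$$
Replace each product by the point mass at $\pi_xz_Q$ with the same integral. The total error is again $O(4^{-k}H)$. The terms with $Q\ne Q'$ then contribute at most $N^{-10}$, by \eqref{reg}. The diagonal terms give $G_{B-k}-G_k=(B+O(k))\kappa$ times a function within $O(4^{-k})$ of $F_n$ in $L^1$. This proves \eqref{var}.

\emph{Step 2: large increments are negligible.} Let $y_n$ be distributed according to Lebesgue measure, and let $y_{m+1}=y_m+\xi_m$, where the $\xi_m$ are independent with densities $\rho_m$. Write $\mathbb E$ for the resulting integral. Then $F_m(y_m)$ is a martingale. Its increment $\Delta=F_{n+B}(y_{n+B})-F_n(y_n)$ has conditional variance $V(y_n)$. We claim that
\begin{equation}\label{lind}
\sum_{\text{blocks}}\mathbb E\big[\Delta^2\min(1,P^3|\Delta|/H)\big]\lesssim P^{-19}H.
\end{equation}

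Put $H'=P^{20}H$ and $h=P^{-50}H$. By \eqref{var} and $\int F_n\cM_n\lesssim H$, the event $\cM_n(y_n)>H'$ contributes $O(B\kappa H/H'+k\kappa)$ per block, which is acceptable. On its complement, stop at the first $m\in[n,n+B)$ for which
$$\int_{|y-y_m|\le4^{1-m}}|F_{m+1}'(y)|\,dy>h.$$
Before stopping, every increment is at most $h$ in modulus. Paths that never stop thus have $|\Delta|\le Bh$, and contribute $O(P^{-27}H)$ in total.

Suppose that we stop at $m$. For $n\le i<m$ we have $|y_m-y_i|\le4^{1-i}$, and hence $F_{i+1}(y_m)\le F_n(y_n)+Bh\lesssim H'$. It follows that $\cM_m(y_m)\lesssim H'$. So only $O(H')$ squares of $\cQ_m$ contribute to $F_{n+B}$ within $4^{1-m}$ of $y_m$. The conditional density of $y_{n+B}$ is $O(4^m)$, so the conditional expectation of $\Delta^2$ is $O(H'^2G_B)$.

By H\"older's inequality, the event of stopping at $m$ has measure
$$\lesssim h^{-4}H'^{7/4}\int|4^{-m}F_{m+1}'|^4\cM_{m+1}^{-7/4}.$$
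By \eqref{good}, and since $G_B\lesssim P^{21}$ and $Nt\le PH$, the stopped paths contribute
$$\lesssim G_BH'^{15/4}h^{-4}PNt\lesssim P^{298}H^{3/4}\le P^{-19}H.$$
This proves \eqref{lind}.

\emph{Step 3: the Laplace transform.} Let $u_n(s)=\int(1-e^{-sF_n})\,dy$ for $0<s\le P^3/H$. Then $u_n'=\int F_ne^{-sF_n}\le1$ and $|u_n''|\le G_n$. Taylor's theorem gives
$$u_{n+B}(s)=u_n(s)-\frac{s^2}2\int e^{-sF_n}V+O\big(s^2\,\mathbb E[\Delta^2\min(1,s|\Delta|)]\big).$$
By \eqref{var}, the first two terms equal $u_n(s)-\frac12B\kappa s^2u_n'(s)+O(s^2k\kappa)$. This in turn equals
$$u_n(s')+O\big(s^2k\kappa+(B\kappa)^2(s^3+Hs^4)\big),\qquad\text{where }\frac1{s'}=\frac1s+\frac{B\kappa}2.$$
Iterate down to an index $n_0\in[B,2B)$, where $u_{n_0}(s)=s+O(s^2P^{21})$. Summing the errors with the help of \eqref{lind}, we obtain
\begin{equation}\label{lap}
u_n(s)=\frac1{1/s+n\kappa/2}+O\Big(\frac{P^{-10}}H\Big)\qquad(B\le n\le2N).
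\end{equation}

\emph{Step 4: the length of the projection.} The support of $F_{N+k}$ has measure at most $a_N+8\cdot4^{-k}$. Hence
$$a_N\ge u_{N+k}(P/H)-8\cdot4^{-k}=(2-o(1))/H.$$
For the upper bound, put $n=N-\lceil N/P\rceil$ and $s=P^2/H$. By \eqref{lap},
$$|\{F_n\ge1/s\}|\le\frac{u_n(P^3/H)}{1-e^{-P}}\le\frac{2+o(1)}H.$$
Let $Q\in\cQ_n$ be a square whose projection contains a point $y$ with $F_n(y)<1/s$. Then the $\nu$-mass within $3\cdot4^{-n}$ of $y$ is $O(4^{-n}/s)$, so $F_{n+2}\le C/s$ on the support of $F_{n+2}^Q$. By \eqref{lap} again, these squares have total $\mu$-measure at most
$$\int_{F_{n+2}\le C/s}F_{n+2}\lesssim\frac{u_{n+2}(2s)-u_{n+2}(s)}s\lesssim P^{-4}.$$
By self-similarity and Lemma \ref{l3}, their contribution to $a_N$ is $\lesssim P^{-4}a_{N-n}\lesssim P^{-2}/H$. Thus $a_N\le(2+o(1))/H$.
\end{proof}

\section{Concluding remarks}

The logarithm in Theorem \ref{t1} comes from the slopes $\frac12\cdot4^{-j}$ and their symmetric images. At these slopes the projection of $E$ is a finite union of intervals. By the second part of Theorem \ref{t2}, the other projections of positive length produce no logarithm.

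The proof uses the particular digits of $\cC$ in several places: the inequality $27/32<1$ in Lemma \ref{l1}, the explicit gaps and sine formula in Case 3, and the separation of frequencies in Lemma \ref{l7}. We make no claim for other self-similar sets, but the result suggests a question. Consider a strongly separated planar set of dimension one generated by homotheties of equal ratio. Is the Favard length of its $n$th generation of order $\log n/n$ when some projection is a finite union of intervals, and of order $1/n$ otherwise?

Let $\Omega_n$ be the set of left endpoints of the intervals of $\cC_n$. As in \cite{KB,HRS}, Theorem \ref{t2} shows that the directional maximal operator $M_{\Omega_n}$ has norm $\gtrsim(\log n)^{1/p}$ on $L^p(\mathbb R^2)$, now with an explicit test set. Is this the true order of the norm for $p>2$?

\end{document}
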